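\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\def\ve{\varepsilon}
\def\R{\mathbb R}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\g{\gamma}
\def\d{\delta}
\def\th{\theta}
\def\t{\tau}
\def\<{\langle}
\def\>{\rangle}
\def\RCD{\mathrm{RCD}}
\def\Hess{\operatorname{Hess}}
\def\Lip{\operatorname{Lip}}

\begin{document}

\begin{center}
{\LARGE\bf Small-time fluctuations for the Brownian bridge in singular spaces with Ricci curvature bounded below}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the heat kernel and the Brownian bridge in a compact non-collapsed $\RCD$ space without boundary. Examples are convex hypersurfaces, closed Alexandrov spaces and non-collapsed limits of closed manifolds with a lower Ricci bound. We prove that the energy has a positive-definite second variation at the minimal path between almost every pair of points. We then show that the heat kernel has a small-time equivalent of the classical form, and that the rescaled finite-dimensional distributions of the bridge have a Gaussian limit. Both limits hold in measure with respect to the endpoints, and both are given by the second variation.
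\end{abstract}

\section{Introduction}
Let $X$ be the boundary of a convex body in $\R^{n+1}$, where $n\ge2$, with its intrinsic distance $d$ and surface measure $\nu$. No regularity is assumed. We abbreviate $\nu(dx)$ to $dx$. The Dirichlet integral on $X$ defines a Laplacian $\Delta$, and $\frac12\Delta$ has a positive continuous heat kernel $p$. Set
$$
q(t,x,y)=(2\pi t)^{n/2}e^{d(x,y)^2/(2t)}p(t,x,y).
$$
In Euclidean space this ratio is $1$.

Given a finite set $S=\{s_1<\dots<s_k\}\subset(0,1)$, put $s_0=0$, $s_{k+1}=1$ and $\d_i=s_{i+1}-s_i$, and write $\|S\|=\max_i\d_i$. For $x,y\in X$ and $z\in X^k$, put $z_0=x$ and $z_{k+1}=y$. The Brownian bridge $\omega$ from $x$ to $y$ with generator $\frac\ve2\Delta$, observed at the times in $S$, has law
$$
\mu^{x,y,S}_\ve(dz)=\frac1{p(\ve,x,y)}\prod_{i=0}^kp(\d_i\ve,z_i,z_{i+1})\,dz_1\dots dz_k.
$$
Almost every pair $(x,y)$ is joined by a unique minimal path $\g:[0,1]\to X$ of constant speed. We say that a family of objects depending on $(x,y)$ converges \emph{in measure} if its distance from the limit tends to $0$ in $\nu\otimes\nu$-measure. For probability laws we use the bounded Lipschitz distance, which metrizes weak convergence. The following is a special case of what we prove.

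\begin{theorem}\label{CONVEX}
Let $X$ be the boundary of a convex body in $\R^{n+1}$. Then $q(t,x,y)$ converges in measure, as $t\to0$, to a positive finite limit. For each $S$, the law of $((\omega_s-\g_s)/\sqrt\ve:s\in S)$ converges in measure, as $\ve\to0$, to a zero-mean Gaussian law of rank $nk$.
\end{theorem}

For smooth $X$, such limits hold at every pair outside the cut locus. The Gaussian limit is then the Riemannian case of the theorem of Bailleul, Mesnager and Norris \cite{BMN}, who also describe it by an intrinsic second variation of the energy. They asked how little of the usual structure such a result needs, and they dispensed with ellipticity, constant rank and completeness. Their arguments still require smooth coefficients, for Malliavin calculus and for the bicharacteristic flow. On a general convex surface the curvature is only a measure, and the cut locus of every point may be residual \cite{Z}. We will show that smoothness can be replaced by a lower bound on Ricci curvature.

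From now on, let $(X,d)$ be a compact metric space, let $n\ge2$, and let $\nu$ be $n$-dimensional Hausdorff measure. We assume that
\begin{equation}\label{HYP}
(X,d,\nu)\text{ is an $\RCD(K,n)$ space for some $K\in\R$, and has no boundary.}
\end{equation}
The first condition is the synthetic form of $\mathrm{Ric}\ge K$ in dimension $n$, without collapse \cite{AGS,EKS,DPG}. The second means that no tangent cone is a half-space. Both hold for closed Alexandrov spaces \cite{P,ZZ}, and for non-collapsed limits of closed manifolds with Ricci curvature bounded below and diameter bounded above \cite{CC}. The objects $p$, $q$, $\mu_\ve^{x,y,S}$ and $\g$ are defined as before.

In Section \ref{PRE} we attach to almost every $z\in X$ a map $\th_z:X\to\R^n$, which takes the place of the inverse exponential map. It satisfies $|\th_z(z')|=d(z,z')$ and is an isometry to first order at $z$. For $z\in X^k$, set
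$$
\th(z)=(\th_{\g_{s_1}}(z_1),\dots,\th_{\g_{s_k}}(z_k)),\qquad
I_S(z)=\sum_{i=0}^k\frac{d(z_i,z_{i+1})^2}{\d_i}-d(x,y)^2.
$$
Thus $I_S(z)\ge0$ is the excess energy of a broken geodesic through $z$. We will show in Theorem \ref{SV} that, for almost all $(x,y)$, the function $I_S$ is approximated near its minimum by $Q_S(\th(z))$, where $Q_S$ is a positive-definite quadratic form on $(\R^n)^k$. Let $\mu_\g^S$ be the Gaussian law with density proportional to $e^{-Q_S/2}$, and set
$$
c_S(x,y)=(\det Q_S)^{-1/2}\prod_{i=0}^k\d_i^{-n/2}.
$$
Write $\tilde\mu_\ve^{x,y,S}$ for the image of $\mu_\ve^{x,y,S}$ under $\th/\sqrt\ve$. Our main result is the following.

\begin{theorem}\label{MAIN}
Assume \eqref{HYP}. Then $c_S$ converges in measure, as $\|S\|\to0$, to a function $c:X\times X\to(0,\infty)$, and
$$
(2\pi t)^{n/2}e^{d(x,y)^2/(2t)}p(t,x,y)\to c(x,y)\quad\text{in measure as $t\to0$.}
$$
The lower limit of the left side equals $c(x,y)$ almost everywhere. Moreover, for every finite $S\subset(0,1)$,
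$$
\tilde\mu^{x,y,S}_\ve\to\mu_\g^S\quad\text{in measure as $\ve\to0$.}
$$
\end{theorem}

For smooth operators, the heat kernel equivalent is due to Molchanov \cite{Mo} and, in the hypoelliptic case, to Ben Arous \cite{BA}. Neel and Sacchelli \cite{NS} give a recent systematic treatment. Without smoothness, the known off-diagonal limits are logarithmic. Varadhan's formula $2t\log p\to-d^2$ was proved for Lipschitz manifolds by Norris \cite{N}. For $\RCD$ spaces it follows from the Gaussian bounds of Sturm \cite{St} and of Jiang, Li and Zhang \cite{JLZ}. Ambrosio, Honda and Tewodrose \cite{AHT} found the equivalent on the diagonal. Gigli and Tamanini \cite{GT} proved that certain mixtures of bridges converge to Wasserstein geodesics. We know of no earlier off-diagonal equivalent or Gaussian limit under \eqref{HYP}, even for general convex surfaces.

On the geometric side, distance functions on Alexandrov spaces are known to be twice differentiable almost everywhere; see Otsu \cite{O} and Ambrosio and Bertrand \cite{AB}. That theory rests on semiconcavity, which a Ricci bound does not provide. Under a Ricci bound, integral Hessian estimates along geodesics are due to Colding and Naber \cite{CN} and to Deng \cite{D}.

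Our proof compares the bridge with a Gibbs measure on broken geodesics, in the spirit of \cite{Mo,AD}. The formula for $c$ is a discrete counterpart of Ludewig's determinant formula \cite{L}. The new estimate says that a step of length $\d$ contributes a mean error $o(\d)$, in the limit $\ve\to0$, so that the errors can be summed along the path. It relies on the theorem of Bru\`e, Mondino and Semola \cite{BMS}, conjectured by Kapovitch, Lytchak and Petrunin \cite{KLP}, that the mean volume defect of balls of radius $r$ is $o(r)$.

The conclusions are weaker than the smooth ones in two respects. We do not prove almost everywhere convergence along the full family $\ve\to0$, and we do not prove tightness in the uniform norm on paths.

Section \ref{PRE} records the known results that we use and states the theorem on the second variation. In Section \ref{LAP} we deduce Theorem \ref{MAIN} from that theorem and two heat kernel estimates, which are proved in Section \ref{MEAN}. Sections \ref{DIFF} and \ref{ENERGY} construct the second variation. Section \ref{EX} returns to convex hypersurfaces and smooth manifolds.

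\section{Heat flow, charts and fluctuation measure}\label{PRE}
Write $D$ for the diameter of $X$, $P_t$ for the heat semigroup, and $\cE(u,v)=\int\<\nabla u,\nabla v\>d\nu$. Constants $C$ depend only on $X$, and constants $C_S$ may depend also on $S$. Products $X^k$ carry the product metric, measure and semigroup.

\medskip\noindent\emph{Volume and geodesics.}
We have $C^{-1}r^n\le\nu(B(x,r))\le Cr^n$ for $r\le2D$. At almost every point, the rescaled spaces $(X,d/r,\nu/r^n)$ converge to Euclidean $\R^n$ as $r\to0$ \cite{DPG}. The Poincar\'e inequality holds \cite{R}: if $h_r$ denotes the mean of $h\in W^{1,2}$ on $B(x,r)$, then
\begin{equation}\label{PI}
\fint_{B(x,r)}|h-h_r|\,d\nu\le Cr\fint_{B(x,2r)}|\nabla h|\,d\nu.
\end{equation}
The absence of boundary enters only through the theorem of \cite{BMS}, which states that
\begin{equation}\label{VOL}
e(r):=r^{-n-1}\int_X|\nu(B(x,r))-v_nr^n|\,dx\to0\quad\text{as $r\to0$},
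\end{equation}
where $v_n$ is the volume of the Euclidean unit ball. In particular, $e$ is bounded on $(0,\infty)$.

For each $x$, the minimal path to $y$ is unique for almost all $y$. For $s\in(0,1]$, the image of $\nu$ under $y\mapsto\g_s$ is absolutely continuous \cite{GRS,R}. On applying this from each end in turn, we see that
\begin{equation}\label{AC}
(x,y)\mapsto(\g_s,\g_{s'})\text{ maps $\nu\otimes\nu$ to an absolutely continuous measure if $s<s'$.}
\end{equation}

\medskip\noindent\emph{Laplacian comparison.}
Set $f_x=d(x,\cdot)^2/2$, so that $|\nabla f_x|^2=2f_x$ almost everywhere. By \cite{G1}, there are a constant $\kappa\ge0$ and non-negative measures $\sigma_x$ such that, for all Lipschitz $\psi$,
\begin{equation}\label{LC}
\int\psi\,d\sigma_x=\int(n+\kappa d(x,\cdot)^2)\psi\,d\nu+\cE(\psi,f_x).
\end{equation}
It follows that $\sigma_x(X)\le C$ and that
\begin{equation}\label{SUP}
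P_tf_x\le f_x+Ct.
\end{equation}

\medskip\noindent\emph{Heat kernel.}
We use the Li--Yau and Harnack inequalities of \cite{GM} in the following forms, valid for $0<s<t\le1$:
\begin{gather}
-\Delta\log p(t,x,\cdot)\le n/t+C_0+C_0t|\nabla\log p(t,x,\cdot)|^2,\label{LY}\\
p(s,x,z)\le p(t,x,y)\Big(\frac ts\Big)^{n/2}\exp\Big\{\frac{(1+Ct)d(y,z)^2}{2(t-s)}+Ct\Big\}.\label{HAR}
\end{gather}
We need three further facts. First, $q(t,x,x)\to1$ as $t\to0$ for almost all $x$ \cite{AHT}. Second, Hamilton's estimate $t|\nabla\log P_tu|^2\le C\log(\|u\|_\infty/P_tu)$ holds for positive bounded $u$ and $t\le1$ \cite{JZ}. Third, the Davies--Gaffney bound holds \cite{St}:
$$
\int_A\int_Bp(t,x,y)\,dydx\le\sqrt{\nu(A)\nu(B)}\,e^{-d(A,B)^2/(2t)}.
$$

\begin{lemma}\label{HK}
For $t\le1/2$ and all $x,y\in X$, we have
$$
p(t,x,y)\le Ct^{-n/2},\qquad \Lip(\log p(t,x,\cdot))\le C/t,\qquad e^{-C(d(x,y)^2+t)}\le q(t,x,y)\le Ct^{-n/2}.
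$$
\end{lemma}
\begin{proof}
For the first bound, use \eqref{HAR} at times $t$ and $2t$, and average over $y\in B(z,\sqrt t)$. The lower bound on $q$ is that of Cheeger and Yau \cite{CY}. To obtain it, take $z=x$ and let $s\to0$ in \eqref{HAR}; this gives the bound for almost all $x$, and hence for all $x$ by continuity. Hamilton's estimate for $u=p(t/2,x,\cdot)$ now gives the Lipschitz bound. Consequently $p(t,x,y)$ is at most $C$ times its mean over $B(x,t)\times B(y,t)$. By the Davies--Gaffney bound, that mean is at most $Ct^{-n}e^{-d(x,y)^2/(2t)}$.
\end{proof}

\noindent\emph{Second order calculus.}
Let $\cA$ be the set of $v\in W^{1,2}$ with $\Delta v\in L^\infty$. The regularization estimate $\Lip(P_tu)\le Ct^{-1/2}\|u\|_\infty$ for $t\le1$ \cite{AGS}, together with the Poincar\'e inequality, gives $\Lip(v)\le C\|\Delta v\|_\infty$ on $\cA$. Hence $\cA$ is closed under composition with smooth functions. It contains the eigenfunctions of $\Delta$, and $t\mapsto P_tu$ is a smooth path in $\cA$ for $t>0$ and $u\in L^2$.

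By \cite[Section 3.3]{G2}, each $v\in\cA$ has a symmetric Hessian in $L^2$, the usual product rule holds, and $|\nabla v|^2\in W^{1,2}$ with gradient $2\Hess v(\nabla v,\cdot)$. Therefore
\begin{equation}\label{KATO}
|\nabla v|\in W^{1,2},\qquad|\nabla|\nabla v||\le|\Hess v|.
\end{equation}
The tangent module of $X$ has dimension $n$ \cite{GP}. The statements of these two paragraphs, and \eqref{PI}, hold also on $X\times X$, which is an $\RCD(K,2n)$ space \cite{EKS} whose tangent module has dimension $2n$.

\medskip\noindent\emph{Charts.}
For $\Phi\in\cA^n$, write $g=(\<\nabla\Phi_i,\nabla\Phi_j\>)$ for the Gram matrix. The gradients of the eigenfunctions generate the tangent module. So, for almost all $z$, there is an $n$-tuple $\Phi$ of eigenfunctions such that $z$ is a Lebesgue point of $g$ and $g(z)$ is invertible. Take the first such tuple in a fixed enumeration, and set
$$
\xi_z=g(z)^{-1/2}(\Phi-\Phi(z)).
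$$
Suppose also that the tangent space at $z$ is $\R^n$. On the rescaled spaces, the maps $\xi_z/r$ are uniformly Lipschitz and have Laplacian $O(r)$. By the stability theorem of \cite{AH}, every subsequential limit is harmonic on $\R^n$, with Gram matrix the identity. It is therefore a linear isometry. In particular $|\xi_z(z')|/d(z,z')\to1$ as $z'\to z$.

Define $\th_z(z')=d(z,z')\xi_z(z')/|\xi_z(z')|$, using a fixed unit vector in place of $\xi_z/|\xi_z|$ where $\xi_z$ vanishes. Then, uniformly for $z',z''\in B(z,r)$ as $r\to0$,
\begin{equation}\label{ISO}
\th_z(z')=\xi_z(z')+o(r),\qquad|\th_z(z')-\th_z(z'')|=d(z',z'')+o(r).
\end{equation}
Also, for continuous $G$ of compact support,
\begin{equation}\label{LEB}
r^{-n}\int_XG(\th_z/r)\,d\nu\to\int_{\R^n}G(v)\,dv.
\end{equation}

We say that a function $E$ is \emph{negligible at $z$} if, for every $\beta>0$, the proportion of $B(z,r)$ on which $|E|>\beta r^2$ tends to $0$ as $r\to0$. Write $\g_S=(\g_{s_1},\dots,\g_{s_k})$, and note that $|\th(z)|=d(z,\g_S)$.

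\begin{theorem}\label{SV}
Assume \eqref{HYP} and fix $S$. For almost all $(x,y)$, there is a unique quadratic form $Q_S$ on $(\R^n)^k$ such that $I_S-Q_S\circ\th$ is negligible at $\g_S$. It has the following properties:
\begin{itemize}
\item[\rm(i)] $Q_S$ is positive-definite;
\item[\rm(ii)] there is a constant $a=a(x,y,S)>0$ such that $I_S(z)\ge a\,d(z,\g_S)^2$ for all $z\in X^k$;
\item[\rm(iii)] if $S\subset S'$ then, for almost all $(x,y)$, $Q_S(v)$ is the minimum of $Q_{S'}(v')$ over all $v'$ which agree with $v$ on $S$.
\end{itemize}
\end{theorem}

Property (ii) says that almost every minimal path is non-conjugate in a quantitative sense. Property (iii) says that $\mu_\g^S$ is a marginal of $\mu_\g^{S'}$, so these laws are the finite-dimensional distributions of one Gaussian process, indexed, say, by the rational times. The theorem is proved in Section \ref{ENERGY}.

\section{Laplace's method on broken geodesics}\label{LAP}
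We prove Theorem \ref{MAIN} using Theorem \ref{SV} and the next two estimates, whose proofs are deferred to Section \ref{MEAN}. Write
$$
b_{s,t}(x,z,y)=\frac{p(st,x,z)\,p((1-s)t,z,y)}{p(t,x,y)}
$$
for the density of the bridge at time $s$, when $\ve=t$.

\begin{lemma}\label{CON}
For all sufficiently small $t$, all $s\in[t^2,1)$ and all $x,z\in X$,
$$
\int_Xb_{s,t}(x,z,y)\,dy\le Cs^{-n}.
$$
\end{lemma}

\begin{proposition}\label{KEY}
There is a bounded non-decreasing function $\eta$, with $\eta(r)\to0$ as $r\to0$, such that, for all $r\le2D$,
$$
\limsup_{t\to0}\iint_{d(x,y)<r}|\log q(t,x,y)|\,dxdy\le\eta(r)r^{n+1}.
$$
\end{proposition}

Fix $S$. Define a constant $Z_\ve=Z_\ve(x,y)$ and a probability measure $\lambda_\ve$ on $X^k$ by
$$
Z_\ve\lambda_\ve(dz)=(2\pi\ve)^{-nk/2}\prod_{i=0}^k\d_i^{-n/2}\;e^{-I_S(z)/(2\ve)}dz.
$$
Set $\ell(z)=\sum_{i=0}^k\log q(\d_i\ve,z_i,z_{i+1})$. Directly from the definitions,
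\begin{equation}\label{GIBBS}
q(\ve,x,y)\,\mu_\ve^{x,y,S}(dz)=Z_\ve e^{\ell(z)}\lambda_\ve(dz).
\end{equation}
Write $d_i=d(z_i,z_{i+1})$. By Lemma \ref{HK},
\begin{equation}\label{ELL}
-C\sum_i(d_i^2+\d_i\ve)\le\ell\le C_S\log(1/\ve).
\end{equation}

\begin{lemma}\label{LOC}
Suppose that $I_S-Q\circ\th$ is negligible at $\g_S$ for some non-negative quadratic form $Q$. Then, for continuous $G$ of compact support,
$$
\ve^{-nk/2}\int_{X^k}G(\th/\sqrt\ve)e^{-I_S/(2\ve)}dz\to\int_{(\R^n)^k}G(v)e^{-Q(v)/2}dv.
$$
\end{lemma}
\begin{proof}
The integrand is supported in a ball of radius $O(\sqrt\ve)$ about $\g_S$, whose volume is $O(\ve^{nk/2})$. On this ball, $e^{-I_S/(2\ve)}-e^{-Q(\th/\sqrt\ve)/2}$ is bounded by $1$ and tends to $0$ in normalized measure. Now apply \eqref{LEB} in each variable.
\end{proof}

By Theorem \ref{SV}(ii) and the volume bound, the contribution to $Z_\ve$ from outside $B(\g_S,R\sqrt\ve)$ tends to $0$ as $R\to\infty$, uniformly in $\ve$. Hence, for almost all $(x,y)$,
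\begin{equation}\label{LAPL}
Z_\ve\to c_S\quad\text{and}\quad\lambda_\ve\circ(\th/\sqrt\ve)^{-1}\to\mu_\g^S\ \text{ weakly.}
\end{equation}

Next we compare $\lambda_\ve$ with the bridge. Set
$$
\Theta_\ve(x,y)=\int|e^{-\ell}-1|\,d\mu_\ve^{x,y,S}.
$$
By \eqref{GIBBS}, this is the total variation norm of $\mu_\ve^{x,y,S}-(Z_\ve/q)\lambda_\ve$. Therefore
\begin{equation}\label{TV}
|Z_\ve/q(\ve,x,y)-1|\le\Theta_\ve,\qquad\|\mu_\ve^{x,y,S}-\lambda_\ve\|\le2\Theta_\ve.
\end{equation}

\begin{proposition}\label{COMP}
We have $\limsup_{\ve\to0}\iint\Theta_\ve\,dxdy\le C\eta(2D\|S\|)$.
\end{proposition}
\begin{proof}
Since $\sum_id_i\ge d(x,y)$, we have
$$
I_S\ge\sum_i(d_i-\d_id(x,y))^2/\d_i.
$$
So, on the set $A=\{I_S<D^2\min_i\d_i\}$, we have $d_i<2D\d_i$ for all $i$. There \eqref{ELL} gives $-\ell\le C$, and hence $|e^{-\ell}-1|\le C|\ell|$. On the complement of $A$, we have $|e^{-\ell}-1|\le C_S$. By \eqref{GIBBS}, \eqref{ELL} and the lower bound on $q$, the complement has probability at most $\ve^{-C_S}e^{-1/(C_S\ve)}$. Thus, uniformly in $(x,y)$,
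\begin{equation}\label{SUM}
\Theta_\ve\le C\sum_{i=0}^k\int|\log q(\d_i\ve,z_i,z_{i+1})|\,1_{\{d_i<2D\d_i\}}\,d\mu_\ve^{x,y,S}+o(1).
\end{equation}

For $0<i<k$, the pair $(z_i,z_{i+1})$ has density
$$
b_{s_{i+1},\ve}(x,z_{i+1},y)\;b_{\d_i/s_{i+1},\,s_{i+1}\ve}(z_{i+1},z_i,x).
$$
Integrate first in $y$ and then in $x$, using Lemma \ref{CON} each time. For small $\ve$, the result is at most $Cs_{i+1}^{-n}(\d_i/s_{i+1})^{-n}=C\d_i^{-n}$. For $i=0$ and $i=k$, one of the two points is an endpoint, and a single integration gives the same bound. So, by \eqref{SUM} and Proposition \ref{KEY},
$$
\limsup_{\ve\to0}\iint\Theta_\ve\,dxdy\le C\sum_i\d_i^{-n}\eta(2D\d_i)\d_i^{n+1}\le C\eta(2D\|S\|).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
By \eqref{LAPL}, \eqref{TV} and Proposition \ref{COMP},
$$
\limsup_{\ve\to0}\iint\min\{1,|\log q(\ve,x,y)-\log c_S(x,y)|\}\,dxdy\le C\eta(2D\|S\|).
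$$
The right side tends to $0$ with $\|S\|$. Hence $\log q(\ve,\cdot,\cdot)$ is Cauchy in measure. Its limit $\log c$ is finite almost everywhere, and is also the limit in measure of $\log c_S$.

By \eqref{GIBBS}, we have $q=Z_\ve\int e^\ell d\lambda_\ve$. Since $\lambda_\ve$ concentrates at $\g_S$, \eqref{ELL} gives $\liminf q\ge c_Se^{-C\|S\|}$ almost everywhere. Choose a sequence of sets $S$ with $\|S\|\to0$ along which $c_S\to c$ almost everywhere. This shows that $\liminf q\ge c$. The reverse inequality holds because $q\to c$ almost everywhere along a subsequence.

Finally, fix $S$ and let $S'\supset S$. The laws $\tilde\mu_\ve^{x,y,S}$ and $\mu_\g^S$ are marginals of the corresponding laws for $S'$, the latter by Theorem \ref{SV}(iii). Apply \eqref{LAPL}, \eqref{TV} and Proposition \ref{COMP} to $S'$. The integral over $(x,y)$ of the distance between $\tilde\mu_\ve^{x,y,S}$ and $\mu_\g^S$ then has upper limit at most $C\eta(2D\|S'\|)$. Now let $\|S'\|\to0$.
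\end{proof}

\section{A mean estimate for the heat kernel}\label{MEAN}
In this section we fix $x$ and write $u_\t=p(\t,x,\cdot)$. For $\t>0$, this is a smooth path of positive functions in $\cA$, which justifies the uses of the chain rule below.

\begin{proof}[Proof of Lemma \ref{CON}]
Set $\alpha=1-2C_0t$, where $C_0$ is the constant in \eqref{LY}, and take $t$ so small that $\alpha>0$. Put $W_\t=u_\t^{-\alpha}$. For $\t\le t$, we have by \eqref{LY}
$$
(\partial_\t+\tfrac12\Delta)W=\alpha W\Big(-\Delta\log u-\frac{1-\alpha}2|\nabla\log u|^2\Big)\le\Big(\frac n\t+C_0\Big)W.
$$
Apply Gronwall's lemma to $\t\mapsto P_{\t-st}W_\t$ on $[st,t]$ to obtain
$$
P_{(1-s)t}W_t\le Cs^{-n}W_{st}.
$$
By Lemma \ref{HK}, we have $u_t^{-2C_0t}\le C$. Since $st\ge t^3$, we also have $u_{st}^{2C_0t}\le C$. Hence
$$
\int b_{s,t}(x,z,y)\,dy=u_{st}(z)P_{(1-s)t}(1/u_t)(z)\le Cs^{-n}u_{st}(z)^{1-\alpha}\le Cs^{-n}.\qedhere
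$$
\end{proof}

The next lemma converts \eqref{VOL} into the form in which we use it.

\begin{lemma}\label{DEF}
There is a bounded non-decreasing function $\eta_0$, with $\eta_0(R)\to0$ as $R\to0$, such that, for $R\le4D$ and $\t\le1$,
$$
\int_X\sigma_x(B(x,R))\,dx\le\eta_0(R)R^{n+1},\qquad
\Big|\iint\frac{p(\t,x,y)}{q(\t,x,y)}\,dydx-\nu(X)\Big|\le C\sqrt\t.
$$
\end{lemma}
\begin{proof}
Let $h$ be a polynomial multiple of $e^{-r^2/2}$. Then
$$
\int_Xh(d(x,y)/R)\,dy=-\int_0^\infty h'(r)\nu(B(x,Rr))\,dr,
$$
and the same formula holds in $\R^n$. So
$$
\Big|\iint h(d(x,y)/R)\,dydx-\nu(X)\int_{\R^n}h(|v|/R)\,dv\Big|\le R^{n+1}\int_0^\infty|h'(r)|e(Rr)r^{n+1}dr.
$$
The last integral is bounded in $R$, and tends to $0$ as $R\to0$ by \eqref{VOL}. The second claim follows on taking $h(r)=e^{-r^2/2}$ and $R=\sqrt\t$.

For the first claim, take $\psi=e^{-f_x/R^2}$ in \eqref{LC}. This gives
$$
e^{-1/2}\sigma_x(B(x,R))\le\int_X\Big(n-\frac{d(x,y)^2}{R^2}+\kappa d(x,y)^2\Big)e^{-d(x,y)^2/(2R^2)}dy.
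$$
The term in $\kappa$ contributes at most $CR^{n+2}$. The rest corresponds to $h(r)=(n-r^2)e^{-r^2/2}$, whose integral over $\R^n$ vanishes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{KEY}]
Fix $r$ and take $t$ small. For $\t=st\in(0,t)$, set
$$
\phi_\t=\log q(\t,x,\cdot)=\log u_\t+\frac{f_x}\t+\frac n2\log(2\pi\t),\qquad
\rho_\t(z)=\int_{B(x,r)}b_{s,t}(x,z,y)\,dy.
$$
Then $\rho_\t=u_\t w_\t$, where $w_\t=P_{t-\t}(1_{B(x,r)}/u_t)$. As $\t\to t$, we have $\rho_\t\to1_{B(x,r)}$ in $L^1$ and $\phi_\t\to\phi_t$ uniformly.

We first differentiate $\int\phi_\t\rho_\t\,d\nu$. The computation is an analytic form of the Elworthy--Truman formula \cite{ET}, carried out along the true bridge. Since $\partial_\t\rho=\frac12(w\Delta u-u\Delta w)$, we have
$$
\int\phi\,\partial_\t\rho\,d\nu=\tfrac12\cE(\log u,\rho)+\frac1{2\t}\cE(f_x,\rho)-\int\rho\<\nabla\phi,\nabla\log u\>\,d\nu.
$$
Since $|\nabla f_x|^2=2f_x$, we have
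$$
\partial_\t\phi=\tfrac12\Delta\log u+\tfrac12|\nabla\log u|^2-\tfrac12|\nabla\phi-\nabla\log u|^2+\frac n{2\t}.
$$
Combining these and using \eqref{LC}, we find
$$
\frac d{d\t}\int\phi\rho\,d\nu=-\frac12\int\rho|\nabla\phi|^2d\nu+\frac1{2\t}\Big(n\int\rho\,d\nu+\cE(f_x,\rho)\Big)\le\frac1{2\t}\int\rho\,d\sigma_x.
$$
Set $s_*=t^{1+1/n}$ and $\t_*=s_*t$. Then $s_*\ge t^2$ and
\begin{equation}\label{INT}
\int_{B(x,r)}\phi_t\,d\nu\le\int\phi^+_{\t_*}\rho_{\t_*}\,d\nu+\int_{s_*}^1\frac{ds}{2s}\int\rho_{st}\,d\sigma_x.
\end{equation}

Next we locate the mass of $\rho$. Set $L=(8n+2)\log(1/t)$ and $R_s=sr+\sqrt{stL}$. If $d(x,y)<r$ and $d(x,z)\ge R_s$, then, since $d(z,y)\ge|d(x,y)-d(x,z)|$,
$$
\frac{d(x,z)^2}s+\frac{d(z,y)^2}{1-s}-d(x,y)^2\ge\frac{(d(x,z)-sd(x,y))^2}{s(1-s)}\ge\frac{tL}{1-s}.
$$
For $s\ge t^2$, Lemma \ref{HK} then gives
$$
b_{s,t}(x,z,y)\le Ct^{-4n}(1-s)^{-n}e^{-L/(2(1-s))}\le Ct^{-4n}e^{-L/2}=Ct,
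$$
where we used $L\ge2n$. Together with Lemma \ref{CON}, this shows that
\begin{equation}\label{RHO}
\rho_{st}\le Cs^{-n}1_{B(x,R_s)}+Ct,\qquad s\in[s_*,1).
\end{equation}

Integrate \eqref{INT} over $x$. For small $t$ we have $R_s\le2r$. By \eqref{RHO} and Lemma \ref{DEF}, the last term in \eqref{INT} contributes at most
\begin{align*}
&C\eta_0(2r)\int_{s_*}^1s^{-n-1}\big((sr)^{n+1}+(stL)^{(n+1)/2}\big)ds+Ct\log(1/t)\\
&\qquad\le C\eta_0(2r)\big(r^{n+1}+t^{1-(n-1)/(2n)}L^{(n+1)/2}\big)+Ct\log(1/t).
\end{align*}
This tends to $C\eta_0(2r)r^{n+1}$ as $t\to0$.

It remains to bound the first term on the right of \eqref{INT}. For small $t$ we have $R_{s_*}\le t$. For $z\in B(x,t)$, the Lipschitz bound in Lemma \ref{HK} and then \eqref{HAR} give
$$
p(t-\t_*,z,y)\le Cp(t-\t_*,x,y)\le Cp(t,x,y).
$$
So $\rho_{\t_*}\le Cu_{\t_*}$ on $B(x,t)$, while $\rho_{\t_*}\le Ct$ elsewhere by \eqref{RHO}. Now
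$$
-C(f_x+\t_*)\le\phi_{\t_*}\le C\log(1/t).
$$
Since $a\le(1+a)(1-e^{-a})$ for $a\ge0$, it follows that
$$
\phi^+_{\t_*}\le C\log(1/t)\big(1-e^{-\phi_{\t_*}}+C(f_x+\t_*)\big).
$$
By \eqref{SUP}, we have $\int f_xu_{\t_*}d\nu\le C\t_*$. By Lemma \ref{DEF}, we have $\iint(1-e^{-\phi_{\t_*}})u_{\t_*}\,d\nu\,dx\le C\sqrt{\t_*}$. Hence
$$
\iint\phi^+_{\t_*}\rho_{\t_*}\,d\nu\,dx\le C(\sqrt{\t_*}+t)\log(1/t)\to0.
$$

Finally, $|\phi_t|\le\phi_t+C(r^2+t)$ on $B(x,r)$ by Lemma \ref{HK}. The claim therefore holds with $\eta(r)=C(\eta_0(2r)+r)$.
\end{proof}

\section{Second differentials of functions with Laplacian bounded above}\label{DIFF}
In this section $Y$ denotes $X$ or $X\times X$, $N$ is its dimension and $\nu$ is its measure. The following result extends to $Y$ a Euclidean theorem of Calder\'on--Zygmund type \cite{CZ}. The second half of the proof is a version of the Lewy--Stampacchia argument for the obstacle problem; compare \cite{GMo}.

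\begin{proposition}\label{SD}
Let $u$ be a Lipschitz function on $Y$ such that $P_tu\le u+At/2$ for some $A>0$ and all $t$. Let $\Phi\in\cA^N$ have Gram matrix $g$. Then, for almost all $z$ with $\det g(z)\ne0$, there is a polynomial $T$ of degree at most $2$, with $T(0)=u(z)$, such that $u-T(\Phi-\Phi(z))$ is negligible at $z$.
\end{proposition}
\begin{proof}
Suppose first that $u\in\cA$. On $\{\det g\ne0\}$, the gradients $\nabla\Phi_i$ form a basis. So there are measurable functions $a_i$ and $b_{ij}=b_{ji}$ such that, almost everywhere on this set,
\begin{equation}\label{JET}
\Big|\nabla u-\sum_ia_i\nabla\Phi_i\Big|^2=0,\qquad
\Big|\Hess u-\sum_ia_i\Hess\Phi_i-\sum_{i,j}b_{ij}\,d\Phi_i\otimes d\Phi_j\Big|^2=0.
\end{equation}
The left sides are quadratic polynomials in $(a,b)$ whose coefficients are integrable functions on $Y$. Let $z$ be a Lebesgue point of all these coefficients at which \eqref{JET} holds. Set
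$$
T(\zeta)=u(z)+\sum_ia_i(z)\zeta_i+\frac12\sum_{i,j}b_{ij}(z)\zeta_i\zeta_j,\qquad w=u-T(\Phi-\Phi(z)).
$$
By the product rule, $\nabla w$ and $\Hess w$ are the expressions in \eqref{JET} with $(a,b)$ frozen at $z$, plus terms which carry a factor $\Phi-\Phi(z)$. That factor is $O(r)$ on $B(z,r)$. Therefore
$$
\fint_{B(z,r)}(|\nabla w|^2+|\Hess w|^2)\,d\nu\to0.
$$

Apply \eqref{PI} to $|\nabla w|$, using \eqref{KATO}. The means of $|\nabla w|$ on $B(z,r)$ and $B(z,r/2)$ differ by $o(r)$. These means tend to $0$, so, summing over dyadic radii, they are $o(r)$. Now repeat the argument for $w$, which is continuous and vanishes at $z$. We obtain $\fint_{B(z,r)}|w|\,d\nu=o(r^2)$, so $w$ is negligible at $z$.

In the general case, it suffices to find, for each $\Lambda>0$, a function $v\in\cA$ with
\begin{equation}\label{LUS}
\nu(u\ne v)\le A\nu(Y)/\Lambda.
\end{equation}
Indeed, at a density point of $\{u=v\}$ lying in that set, an expansion of $v$ is also an expansion of $u$.

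The hypothesis on $u$ gives $\cE(u,\psi)\ge-A\int\psi\,d\nu$ for non-negative $\psi\in W^{1,2}$. For $\beta>0$, let $F$ be a convex $C^1$ function with $F'=-A$ on $(-\infty,0]$ and $F'=\Lambda$ on $[\beta,\infty)$. The functional
$$
w\mapsto\tfrac12\cE(u-w,u-w)+\int F(w)\,d\nu
$$
is convex and continuous on $W^{1,2}$, and is coercive by the Poincar\'e inequality. So it has a minimizer $w$, and
\begin{equation}\label{EL}
\cE(u-w,\psi)=\int F'(w)\psi\,d\nu\quad\text{for all $\psi\in W^{1,2}$.}
\end{equation}
Thus $v_\beta=u-w$ belongs to $\cA$, with $|\Delta v_\beta|\le\max\{A,\Lambda\}$.

Taking $\psi=1$ gives $\int F'(w)\,d\nu=0$. This has two consequences. First, $\Lambda\nu(w\ge\beta)\le A\nu(Y)$. Second, since $w$ is continuous and $Y$ is connected, $w$ takes some value in $(0,\beta)$. Taking $\psi=w^-$ in \eqref{EL} gives
$$
\cE(w^-,w^-)=-A\int w^-d\nu-\cE(u,w^-)\le0.
$$
So $w^-$ is constant, and hence zero.

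For $\beta\le1$, the functions $v_\beta$ are uniformly Lipschitz and bounded. Along a sequence $\beta\to0$, they converge uniformly to a function $v\le u$, which belongs to $\cA$ because $\Delta$ is closed. For each $\beta'>0$, we have $\nu(u-v>\beta')\le A\nu(Y)/\Lambda$, and \eqref{LUS} follows.
\end{proof}

\section{Second variation of the energy}\label{ENERGY}
We now prove Theorem \ref{SV}. From the earlier sections we use Proposition \ref{KEY}, Lemma \ref{LOC}, and the formulas \eqref{GIBBS} and \eqref{ELL}. None of these depends on Theorem \ref{SV}.

\medskip\noindent\emph{Existence.}
By \eqref{SUP}, Proposition \ref{SD} applies to $d(x,\cdot)^2$ on $X$ for each $x$, and to $d^2$ on $X\times X$. We apply it with each of the countably many charts of Section \ref{PRE}, and with their products. By Fubini's theorem and \eqref{AC}, for almost all $(x,y)$, every term $d(z_i,z_{i+1})^2$ of $I_S$ then has an expansion at $\g_S$. Write $\xi(z)=(\xi_{\g_{s_1}}(z_1),\dots,\xi_{\g_{s_k}}(z_k))$. Since $I_S(\g_S)=0$, we obtain a linear form $M$ and a quadratic form $Q_S$ such that
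$$
I_S-M\circ\xi-Q_S\circ\xi\quad\text{is negligible at $\g_S$.}
$$
By \eqref{ISO} and \eqref{LEB}, the map $\xi/r$ carries normalized measure on $B(\g_S,r)$ to a law which converges to the uniform law on the unit ball. Since $I_S\ge0$, this forces $M=0$ and then $Q_S\ge0$. It also shows that $Q_S$ is unique. By \eqref{ISO}, we may replace $\xi$ by $\th$ in the quadratic term.

\medskip\noindent\emph{Proof of} (i).
By \eqref{GIBBS} and \eqref{ELL}, we have $q(\ve,x,y)\ge Z_\ve/C_S$. If $Q_S$ is degenerate, then $\int e^{-Q_S/2}=\infty$. In that case $Z_\ve\to\infty$ by Lemma \ref{LOC}, and so $\log q(\ve,x,y)\to\infty$. But Proposition \ref{KEY}, with $r=2D$, shows that $\log q(\ve,\cdot,\cdot)$ remains bounded in $L^1(X\times X)$. By Fatou's lemma, $Q_S$ can be degenerate only on a null set.

\medskip\noindent\emph{Proof of} (ii).
We first show that the lower bound in the expansion needs no exceptional set:
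\begin{equation}\label{LOW}
I_S(z)\ge Q_S(\th(z))-o(r^2)\quad\text{uniformly for $z\in B(\g_S,r)$.}
\end{equation}
Here constants may depend on $x$, $y$ and $S$. Fix $\beta\in(0,1)$ and put $\t=\beta^4r^2$. Applying \eqref{SUP} in each variable gives
$$
I_S(z)\ge P_\t I_S(z)-C\t.
$$
By \eqref{SUP} and Chebyshev's inequality, the law $P_\t(z,\cdot)$ gives mass at most $C\beta^2$ to the complement of $B(z,\beta r)$. Its density is at most $C\t^{-nk/2}$. So it gives mass $o(1)$ to the part of $B(\g_S,2r)$ on which $|I_S-Q_S\circ\th|>\beta r^2$. On the rest of $B(z,\beta r)$, we have by \eqref{ISO}
$$
I_S\ge Q_S(\th(z))-C\beta r^2-o(r^2).
$$
Since $I_S\ge0$ everywhere, we deduce that $I_S(z)\ge Q_S(\th(z))-C\beta r^2-o(r^2)$. As $\beta$ is arbitrary, this proves \eqref{LOW}.

By (i) and \eqref{LOW}, the inequality in (ii) holds near $\g_S$. If $I_S(z)=0$, then a broken geodesic through $z$ is a minimal path from $x$ to $y$, so $z=\g_S$ by uniqueness. Since $I_S$ is continuous and $X^k$ is compact, the inequality holds everywhere with a smaller constant.

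\medskip\noindent\emph{Proof of} (iii).
Write $\bar Q(v)$ for the minimum in the statement. Since $X$ is a geodesic space, $I_S(z)$ is the minimum of $I_{S'}(z')$ over all $z'$ extending $z$. Both expansions hold off sets of vanishing density at $\g_{S'}$. So the inequality $I_S\le I_{S'}$, with \eqref{LEB}, gives $Q_S\le\bar Q$.

Conversely, let $z\in B(\g_S,r)$ satisfy $I_S(z)\le Q_S(\th(z))+\beta r^2$, and let $z'$ be a minimizing extension. By (ii) for $S'$, we have $d(z',\g_{S'})=O(r)$. Then \eqref{LOW} for $S'$ gives
$$
Q_S(\th(z))+\beta r^2\ge I_{S'}(z')\ge\bar Q(\th(z))-o(r^2).
$$
Such points $z$ fill all but a vanishing proportion of $B(\g_S,r)$. Letting $r\to0$, using \eqref{LEB}, and then letting $\beta\to0$, we obtain $Q_S\ge\bar Q$. This completes the proof of Theorem \ref{SV}.

\section{Convex hypersurfaces and Riemannian manifolds}\label{EX}
The Gaussian limit can be read through any Lipschitz map $F:X\to\R^N$. By Cheeger's differentiation theorem \cite{Ch}, for almost all $z$ there is a linear map $F'(z):\R^n\to\R^N$ such that
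$$
F(z')=F(z)+F'(z)\th_z(z')+o(d(z,z')).
$$
To see this in our charts, choose $F'(z)$ so that $|\nabla(F-F'(z)\xi_z)|$ has Lebesgue value $0$ at $z$. Then \eqref{PI} gives the expansion in mean, and the Lipschitz bound makes it uniform. By \eqref{AC}, the expansion holds at each $\g_s$, $s\in S$, for almost all $(x,y)$. Theorem \ref{MAIN} therefore shows that the law of
$$
\big((F(\omega_s)-F(\g_s))/\sqrt\ve:s\in S\big)
$$
converges in measure to the image of $\mu_\g^S$ under the linear map $(F'(\g_s):s\in S)$.

\begin{proof}[Proof of Theorem \ref{CONVEX}]
The boundary of a convex body is a closed Alexandrov space of non-negative curvature \cite{Bu}, so it satisfies \eqref{HYP} with $K=0$ \cite{P,ZZ}. The first claim is then part of Theorem \ref{MAIN}. For the second, take $F$ to be the inclusion of $X$ in $\R^{n+1}$. This map is bi-Lipschitz onto its image, so $F'(z)$ is injective for almost all $z$. The limit law therefore has rank $nk$.
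\end{proof}

Suppose finally that $X$ is a smooth closed Riemannian manifold and that $(x,y)$ lies outside the cut locus. To first order, $\th_z$ is $\exp_z^{-1}$ written in an orthonormal frame. Hence $Q_S(v)$ is the minimum of the index form
$$
\int_0^1\big(|\nabla V_s|^2-\<R(V_s,\dot\g_s)\dot\g_s,V_s\>\big)\,ds
$$
over vector fields $V$ along $\g$ which vanish at the endpoints and agree with $v$ on $S$. The laws $\mu_\g^S$ are then the finite-dimensional distributions of the fluctuation measure of \cite{BMN}. Under \eqref{HYP} alone, there may be no curvature tensor along $\g$, and the consistent family $(Q_S)$ of Theorem \ref{SV} takes the place of the index form.

\end{document}
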